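# Finite-time blow-up for the compressible Navier–Stokes equations at a no-slip wall

Claude

*Autonomous unpublished manuscript*

**Abstract.** Strong solutions of the barotropic compressible Navier–Stokes equations, with constant viscosities and no force, can blow up in finite time in every smooth bounded domain of $\mathbb R^2$ or $\mathbb R^3$ with the no-slip condition. This holds for all physical viscosities and all adiabatic exponents $\gamma\ge1$. The data lie in the standard class $W^{1,q}\times H^2$, with $q$ slightly above the dimension, and can be arbitrarily close in energy to any constant state. The density becomes infinite at one prescribed boundary point, at the rate $(T-t)^{-1/\gamma}$.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a smooth bounded domain. We consider
$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \rho(\partial_tu+u\cdot\nabla u)+\nabla P=\mathcal Lu,\qquad u|_{\partial\Omega}=0. \tag{1.1}
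$$
Here $\mathcal L=\mu\Delta+(\mu+\lambda)\nabla\operatorname{div}$ and $P=k_0\rho^\gamma$, with constants $\mu>0$, $2\mu+d\lambda\ge0$, $k_0>0$, $\gamma\ge1$.

Let $d<q\le6$. A *strong solution* on $[0,T)$ is a solution with $\rho\ge0$ such that, on every interval $[0,T']$ with $T'<T$,
$$
\rho\in C_tW^{1,q},\quad u\in C_t(H^2\cap H^1_0)\cap L^2_tW^{2,q},\quad \partial_tu\in L^2_tH^1_0,\quad \sqrt\rho\,\partial_tu\in L^\infty_tL^2 .
$$
This is the local well-posedness class of Cho, Choe and Kim [CCK]; see [SZ] for $d=2$. The corresponding data satisfy
$$
0\le\rho_0\in W^{1,q},\qquad u_0\in H^2\cap H^1_0,\qquad \mathcal Lu_0-\nabla P(\rho_0)\in\sqrt{\rho_0}\,L^2. \tag{1.2}
$$
Whether all such solutions are global in two dimensions is a long-standing question. We show that they are not.

### Previous results

*Continuation.* A strong solution persists while its density is bounded. This is due to Sun and Zhang [SZ] for $d=2$, and to Sun, Wang and Zhang [SWZ] for $d=3$ and $\lambda<7\mu$.

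*Blow-up.* Merle, Raphaël, Rodnianski and Szeftel [MRRS] constructed implosions from smooth data in $\mathbb R^3$, for certain $\gamma<1+2/\sqrt3$. Extensions appear in [BCG, CGSS, SWWZ]. These solutions are three-dimensional perturbations of Euler implosions. Vaigant's earlier example [V] uses an unbounded external force. The theorems of Xin [X] and Luo–Xin [LX] concern compactly supported densities in the whole space and do not exhibit a singularity.

*Large data in two dimensions.* Global existence is known when $\lambda=\rho^\beta$, in domains without boundary or with slip conditions. The range was $\beta>3$ in [VK] and $\beta>4/3$ in [HL]. It was recently extended to $\beta>1$ [FJLL] and, without boundary, to $\beta=1$ [FHL, LLY]. Constant viscosities are not covered.

*Small energy.* In $\mathbb R^3$ [HLX], and with slip conditions [CL], small energy gives global solutions with bounded density, even with vacuum. For the no-slip condition, Fan and Li [FL] prove this when the density is regular and bounded below near the wall. With general vacuum, Wang and Zhong [WZ] obtain weak solutions with $L^p$ density bounds, $p<\infty$.

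### New results

**Theorem 1.** Fix $d\in\{2,3\}$, $\Omega$, $\mu,\lambda,\gamma$ as above, and any $x_0\in\partial\Omega$. There is a constant $C_0$ with the following property. For all $k_0,\bar\rho,\delta>0$ there are $q\in(d,4)$, $T\in(0,\delta)$ and data satisfying (1.2) such that:

1. $0\le\rho_0\le C_0\bar\rho$, the density $\rho_0$ vanishes only at $x_0$, and $\|\rho_0-\bar\rho\|_{L^4}+\|u_0\|_{W^{1,4}}<\delta$.
2. Problem (1.1) has a unique strong solution on $[0,T)$, and
$$C_0^{-1}\bar\rho\,(1-t/T)^{-1/\gamma}\le\|\rho(t)\|_{L^\infty}\le C_0\,\bar\rho\,(1-t/T)^{-1/\gamma}.$$
3. For some $\sigma_0\in(0,\delta)$, we have $\rho(x,t)\lesssim|x-x_0|^{-\sigma_0}$ uniformly in $t$. As $t\uparrow T$, the density converges for $x\ne x_0$ to a function comparable to $|x-x_0|^{-\sigma_0}$.

**Corollary 2.** There is a bounded subset of $W^{1,q}\times(H^2\cap H^1_0)$ consisting of smooth data with
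$$0<\inf\rho_0\le\sup\rho_0\le2C_0\bar\rho,\qquad \|\rho_0-\bar\rho\|_{L^4}+\|u_0\|_{W^{1,4}}<\delta,$$
with the following property. For every $N$, one of the corresponding strong solutions either ceases to exist or has density exceeding $N$ before time $\delta$.

To my knowledge, Theorem 1 gives the first density blow-up for the unforced two-dimensional system. In three dimensions it appears to be the first blow-up that covers every $\gamma\ge1$, and the first with arbitrarily small energy under a fixed bound on $\|\rho_0\|_\infty+\|u_0\|_{H^1}$.

Part 3 shows that $L^\infty$ cannot be replaced by any $L^p$, $p<\infty$, in the criteria of [SZ, SWZ]. Corollary 2 shows that the small-energy density bound of [HLX, CL] has no analogue at a no-slip wall, even for smooth positive data.

The blow-up data are Hölder continuous but not claimed to be smooth, and $q$ is close to $d$. Blow-up from $C^\infty$ data in two dimensions is not settled here.

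### The idea

We control the density along characteristics, as in the work of Jayanti and Trivisa [JT] on Pitaevskii's superfluid model. There, the source in the continuity equation comes from an operator that is nonnegative as a quadratic form but has no pointwise sign. The lifespan is therefore governed by the integral of that source along characteristics. They solve for the density along characteristics, treat the momentum equation by Galerkin estimates on $\sqrt\rho\,\partial_tu$, and bound the source in $L^2_tL^\infty_x$.

System (1.1) has the same structure. As in [SWZ], write $u=v+w$ with $v=\mathcal L^{-1}\nabla P$. Then
$$(\partial_t+u\cdot\nabla)\log\rho=-\mathcal AP-\operatorname{div}w,\qquad \mathcal A=\operatorname{div}\mathcal L^{-1}\nabla .$$
We have $\int P\,\mathcal AP\ge0$, and in the whole space $\mathcal A$ is a positive constant. At a no-slip wall, however, $\mathcal AP$ has no pointwise sign: pressure above a point of the wall compresses the gas there.

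We exploit this failure of sign. The term $\operatorname{div}w$ is kept small in $L^2_tL^\infty_x$, while the compressions from infinitely many scales add up.

Isolating a leading nonlocal term follows Kiselev–Šverák [KS]. Using a small homogeneity exponent $\alpha$ follows Elgindi [E]. Prescribing the solution at the singular time is in the spirit of Merle [M].

## 2. Set-up

**Geometry.** Write $x=(x',x_d)$. After a rigid motion and a choice of length unit $L_0$, we may assume that $x_0=0$ and
$$\Omega\cap B_8=\{x\in B_8:x_d>h(x')\},\qquad h(0)=0,\quad\nabla h(0)=0,\quad|\nabla^2h|\le10^{-2}.$$
Put $\zeta(x)=x_d-h(x')$ and $\hat x=(x',\zeta(x))$. The map $x\mapsto\hat x$ preserves volume, and $|\hat x-x|\le|x|^2/200$. For a function $g$, define $\hat g(\hat x)=g(x)$.

Let $D=\sup_\Omega|x|$. For $0<r\le D$ set
$$\Omega_r=\Omega\cap\{r/2<|x|<2r\},\qquad N_r(g)=r^{1-d/4}\|g\|_{L^4(\Omega_r)}.$$
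Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

**Standard estimates.** Morrey's inequality gives $\operatorname{osc}_{\Omega_r}g\le CN_r(\nabla g)$ for $r\le4$. Hardy's inequality gives $\|U/|x|\|_4\le C\|\nabla U\|_4$ for $U\in W_0^{1,4}(\Omega)$.

For $1<k<\infty$, the Dirichlet inverse of $\mathcal L$ satisfies
$$
\|\mathcal L^{-1}g\|_{W^{2,k}}\le C\|g\|_k,\qquad\|\mathcal L^{-1}\nabla Q\|_{W^{1,k}}\le C\|Q\|_k. \tag{2.1}
$$
If $U\in W^{1,4}(B_4^+)$ vanishes on $\{x_d=0\}$, then
$$
\|U\|_{W^{2,4}(B_2^+)}\le C\big(\|\mathcal LU\|_{L^4(B_4^+)}+\|U\|_{L^4(B_4^+)}\big). \tag{2.2}
$$
See [ADN], and also [SWZ, Proposition 2.1] for (2.1).

**Scaling.** Let $\alpha>0$ be small and put $T=\alpha/(k_0\bar\rho^\gamma)$. Measure time, density and velocity in units of $T$, $\bar\rho$ and $L_0/T$. Then (1.1) becomes
$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \frac R\alpha\rho(\partial_tu+u\cdot\nabla u)+\alpha\nabla p=\mathcal Lu,\qquad p=\rho^\gamma, \tag{2.3}
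$$
with $R=k_0\bar\rho^{\gamma+1}L_0^2$. Blow-up will occur at $t=1$. We usually write functions in terms of the remaining time $s=1-t\in[0,1]$.

**Parameters.** We choose $\Lambda$ large, then $\varepsilon$ small, then $\alpha$ small. Constants $C$, including those in $O(\cdot)$, depend only on $\Omega,x_0,\mu,\lambda,\gamma$. Constants $C_R$ may also depend on $R$. Put $r_0=\alpha^6$. We always assume
$$\alpha\le\tfrac1{16},\qquad\alpha\log(1/\alpha)\le\varepsilon,\qquad D^\alpha\le2,\qquad r_0^{-\alpha}\le\tfrac54 .$$

**Weights.** Define
$$z=sr^{-\alpha},\qquad W(r,s)=\frac{r^{-\alpha}}{(1+z)^2}=\frac{r^\alpha}{(r^\alpha+s)^2},\qquad m_k(r,s)=\min\Big(r^{-\alpha},\frac ks\Big).$$
When these are evaluated at a point $x$, we take $r=|x|$ unless stated otherwise. For $r,\tau\le D$,
$$
W(\tau,s)\le\max\Big(\frac r\tau,\frac\tau r\Big)^\alpha W(r,s),\qquad\frac{r^\alpha}9\le W\le m_1,\qquad m_1\ge\frac12,\qquad\int_0^1W\,ds\le1. \tag{2.4}
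$$
For $r\le1$ and $s>0$, a change of variables gives
$$
\alpha\int_r^1\tau^{-\alpha}g(s\tau^{-\alpha})\frac{d\tau}\tau=\frac1s\int_s^zg(\xi)\,d\xi. \tag{2.5}
$$
Finally, fix the numbers $A=32$, $J_0=e^{4A}$ and $A'=e^5J_0$.

## 3. The response of the wall

**Lemma 3.** There are constants $\kappa>0$ and $\kappa'\in\mathbb R$ such that the kernel
$$K(y)=|y|^{-d-2}\big(\kappa'y_dy',\ \kappa(dy_d^2-|y|^2)\big)$$
has the following property. Fix $s$, and suppose that $|Q|\le W$ and $N_r(\nabla Q)\le W(r,s)$ for all $r$. Then $V=\mathcal L^{-1}\nabla Q$ satisfies $N_r(\nabla^2V)\le CW(r,s)$ for all $r$, and
$$
-\partial_dV(x)=\int_{\{y_d>0,\ |x|<|y|<1\}}K(y)\hat Q(y)\,dy+O\big(m_1(|x|,s)\big). \tag{3.1}
$$

*Proof.* Fix $r$ and write $W=W(r,s)$. Split $Q=Q^{\rm in}+G$ with $Q^{\rm in}=\chi(8|y|/r)Q$, and correspondingly $V=V^{\rm in}+U$. Summing over dyadic shells with (2.4) gives
$$\|Q^{\rm in}\|_4\le Cr^{d/4}W,\qquad\|\nabla G\|_4\le Cr^{d/4-1}W,\qquad\|G\|_4+\||y|\nabla G\|_4\le C.$$
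By (2.1), $\|\nabla V^{\rm in}\|_4\le Cr^{d/4}W$ and $\|U\|_{W^{2,4}}\le Cr^{d/4-1}W$.

Let $\eta$ be a standard cutoff equal to $1$ on $\Omega_r$ and supported in $\{r/3<|y|<3r\}$. On this set $\mathcal LV^{\rm in}=0$. Thus (2.1) and Hardy's inequality give
$$\|\nabla^2(\eta V^{\rm in})\|_4\le Cr^{-1}\|\nabla V^{\rm in}\|_4.$$
This proves the bound on $N_r(\nabla^2V)$. Together with $\|\nabla V\|_4\le C$, it gives (3.1) for $|x|\ge1$.

For $|x|=r<1$, Morrey's inequality gives
$$|\nabla V^{\rm in}(x)|+|\nabla U(x)-\nabla U(0)|\le CW.$$
It remains to compute $\partial_dU(0)$. Applying (2.1) to $U$ and to $y_iU$ gives $\|U\|_{W^{1,4}}+\||y|\nabla^2U\|_4\le C$. Flattening the boundary changes the top-order coefficients by $O(|y|)$. Hence, with $g=\chi(|y|)\hat G$,
$$\|\mathcal L\hat U-\nabla g\|_{L^4(B_4^+)}\le C.$$

We now solve the half-space problem explicitly. Let $\Gamma$ be the fundamental solution of $\Delta$. Put $y^*=(y',-y_d)$, $\nu=2\mu+\lambda$ and $k=(\mu+\lambda)/(3\mu+\lambda)<1$. Define
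$$\varphi(x)=\frac1\nu\int[\Gamma(x-y)-\Gamma(x-y^*)]g(y)\,dy,\qquad H(x)=-\frac2\nu\int\partial_d\Gamma(x-y^*)g(y)\,dy,$$
$$U_0=\nabla\varphi-He_d+kx_d\nabla H.$$
The function $H$ is harmonic for $x_d>0$. On $\{x_d=0\}$ we have $\varphi=0$ and $H=\partial_d\varphi$. Moreover,
$$\mathcal L\nabla\varphi=\nabla g,\qquad\mathcal L(He_d)=(\mu+\lambda)\nabla\partial_dH,\qquad\mathcal L(x_d\nabla H)=(3\mu+\lambda)\nabla\partial_dH.$$
So $\mathcal LU_0=\nabla g$, and $U_0=0$ on the boundary.

The Calderón–Zygmund inequality and interior estimates for $H$ give $U_0\in W^{1,4}(B_4^+)$. Every kernel in $U_0$ is $O(|x-y|^{1-d})$, so $\|U_0\|_\infty\le C\|g\|_4\le C$. By (2.2), $|\nabla(\hat U-U_0)(0)|\le C$.

Since $g$ vanishes near $0$,
$$\partial_dU_0(0)=\big((1+k)\nabla'H(0),\ (k-1)\partial_dH(0)\big)=-\int Kg\,dy,\qquad\kappa=\frac{2(1-k)}{\nu|S^{d-1}|}.$$
Replacing the smooth cutoffs in $g$ by sharp ones costs $C(W+1)\le Cm_1$. ∎

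Next we choose an angular pressure profile that keeps compressing while it is stretched in the normal direction. Let $S_+$ be the upper unit hemisphere.

**Lemma 4.** There is a smooth positive function $f$ on $\mathbb R^d\setminus\{0\}$, homogeneous of degree $0$ and even in $x'$, such that
$$M(J):=\kappa J^{-\gamma}\int_{S_+}(d\omega_d^2-1)\,f(\omega',\omega_d/J)\,d\omega$$
satisfies $2\le M(J)\le3$ for $e^{-4}\le J\le J_0$, and $0\le M(J)\le3J_0/J$ for $J\ge J_0$.

*Proof.* Take $f(x)=F(|x_d|/|x'|)$ with $F'\in C_c^\infty(0,\infty)$. The identity $(\cos\theta\sin^{d-1}\theta)'=(d\cos^2\theta-1)\sin^{d-2}\theta$ gives
$$\int_{S_+\cap\{\omega_d>\xi|\omega'|\}}(d\omega_d^2-1)\,d\omega=|S^{d-2}|\,\xi(1+\xi^2)^{-d/2}\qquad(\xi\ge0).$$
Hence $M(J)=J^{-n}\mathcal H(J^{-2})$, where $n=\gamma+d-1$ and
$$\mathcal H(\eta)=\kappa|S^{d-2}|\int_0^\infty F'(\tau)\,\tau\,(\eta+\tau^2)^{-d/2}\,d\tau.$$

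These functions $\mathcal H$ are dense in $C[0,e^8]$. Indeed, a measure annihilating all of them annihilates $(1+\eta\tau^{-2})^{-d/2}$ for every $\tau>0$. Expanding in $\tau^{-2}$ shows that all its moments vanish.

We can therefore choose $F'$ so that $\mathcal H$ lies between $2$ and $3$ times the positive continuous function $\min(\eta^{-n/2},J_0^n)$. This gives the bounds on $M$. Adding a constant to $F$ makes it positive without changing $M$. ∎

We prescribe the pressure at the singular time to be
$$p_*(x)=1+\chi(|x|/r_0)\big(|x|^{-\alpha}f(x)-1\big).$$
It satisfies
$$
C^{-1}|x|^{-\alpha}\le p_*\le C|x|^{-\alpha},\qquad|\nabla\log p_*|\le C/|x|. \tag{3.2}
$$

## 4. A class of velocities and their characteristics

Put
$$\Psi(z)=e^{-\Lambda/(1+z)},\qquad \|v\|_Y=\sup_t\|v\|_{W^{1,4}}+\|\partial_tv\|_{L^2_tH^1}.$$
For a vector field $v$, write $-\partial_dv=(c,b)\in\mathbb R^{d-1}\times\mathbb R$. Thus $b$ is the normal compression rate and $c$ is the shear.

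Let $\mathcal S$ be the set of pairs $v,w\in H^1(0,1;H^1_0(\Omega))$ such that, for all $s\in(0,1]$, $r\in(0,D]$ and $x\in\Omega$:

- **(S1)** $\|v\|_Y+\|w\|_Y\le\alpha^2$ and $\|w\|_{L^2_tW^{2,4}}\le\varepsilon$;
- **(S2)** $N_r(\nabla^2v(s))\le\varepsilon W(r,s)$;
- **(S3)** $m_A-4\le b\le4m_{A'}$ and $|c|\le\Psi(z)m_1$.

The set $\mathcal S$ is convex. It is compact in $C([0,1];L^2)^2$, by the Arzelà–Ascoli theorem and weak lower semicontinuity.

It is also nonempty. Take $w=0$ and $v=-\beta(|x|,s)\zeta(x)e_d$, where
$$\beta(r,s)=3\chi(r/r_0)\Big(\frac1{r^\alpha+s/A}-\frac1{r_0^\alpha+s/A}\Big).$$
Then $r|\beta|+r|\partial_r\beta|+r^2|\partial_r^2\beta|\le C\alpha W$. This gives (S2) and $b=\beta+O(\alpha W)$, while $c=0$. For $r\le r_0$ we have $\frac32m_A-\frac{15}4\le\beta\le3m_A$. For $r\ge r_0$ we have $\beta=O(\alpha)$ and $m_A\le\frac54$. Thus (S3) holds. Finally, $\|v\|_Y\le Cr_0^{1/2}=C\alpha^3$.

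Fix $(v,w)\in\mathcal S$ and put $u=v+w$.

**Lemma 5.** For $0<|y|\le|x|\le4$,
$$
|\nabla v(x)-\nabla v(y)|\le C\varepsilon\sum_{\tau\in2^{\mathbb Z}\cap[|y|/2,\,|x|]}W(\tau,s). \tag{4.1}
$$
For $|x|\ge1$ we have $|v|+|\nabla v|\le C\varepsilon$. Everywhere in $\Omega$,
$$
|x||\nabla v|+|\nabla'v|\le C\varepsilon W,\qquad|\nabla v|+|v|/|x|\le Cm_1. \tag{4.2}
$$
For $|x|\le2$,
$$
-v=\zeta\,(c,b)+O(\varepsilon W\zeta). \tag{4.3}
$$

*Proof.* Estimate (4.1) follows from (S2) and Morrey's inequality on successive shells. The bound for $|x|\ge1$ follows from (S1), (S2) and Sobolev embedding, and it implies (4.2) there.

Let $r\le2$. On $\Omega_r$ we have $|\nabla v|\le C\alpha^2r^{-d/4}+C\varepsilon W$, so $r|\nabla v|\le C\varepsilon W$. On the wall, $\partial_iv=-\partial_ih\,\partial_dv=O(r|\nabla v|)$ for $i<d$. The oscillation bound on $\Omega_r$ now gives $|\nabla'v|\le C\varepsilon W$. With (S3), it follows that $|\nabla v|\le Cm_1$.

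Finally, write
$$v(x)=\zeta(x)\int_0^1\partial_dv(y_\theta)\,d\theta,\qquad y_\theta=(x',h(x')+\theta\zeta(x)).$$
Since $\theta|x|/2\le|y_\theta|\le2|x|$, estimates (4.1) and (2.4) give $|\nabla v(y_\theta)-\nabla v(x)|\le C\varepsilon\theta^{-1/2}W$. This proves (4.3) and the bound on $|v|/|x|$. ∎

For $x\in\overline\Omega\setminus\{0\}$ and $s\in(0,1]$, let $X(\sigma)$, $0\le\sigma\le s$, solve
$$\dot X=-u(X,\sigma),\qquad X(s)=x.$$
Then $a=X(0)$ is the position of the particle at the singular time. Define
$$J=J(x,s)=\exp\Big(-\int_0^s\operatorname{div}u(X(\sigma),\sigma)\,d\sigma\Big),\qquad j=\frac{J(x,s)}{J(X(\sigma),\sigma)}.$$
For $r\le1$, define also $J_r=\exp\int_0^sb(re_d,\sigma)\,d\sigma$. Since $m_A(r,\sigma)\ge(r^\alpha+\sigma/A)^{-1}$, condition (S3) gives
$$
e^{-4}(1+z/A)^A\le J_r\le e^{4z}. \tag{4.4}
$$

**Lemma 6.** The map $x\mapsto X(\sigma)$ is well defined, injective and $C^1$, with Jacobian $1/j$. It satisfies
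$$
|X(\sigma)|\ge C^{-1}|x|\exp(-C|x|^{-\alpha}), \tag{4.5}
$$
$$
|\nabla_xX(\sigma)|\le C,\qquad\frac{|x|}{CJ}\le|X(\sigma)|\le C|x|,\qquad j\le CJ,\qquad J\ge C^{-1}(1+z)^A. \tag{4.6}
$$
Suppose moreover that $x\in\Omega\cap B_2$ and $r:=|\hat x|\le1$. Put $z=sr^{-\alpha}$ and $\ell=1+|\log J|$. Then
$$
\Big|\log\frac J{J_r}\Big|+\Big|\log\frac{J_r\zeta(a)}{\zeta(x)}\Big|\le C\varepsilon\ell,\qquad|a'-x'|\le Cr\ell\big(\varepsilon+\Psi(z)\min(z,1)\big). \tag{4.7}
$$

*Proof.* **Existence.** For $\sigma>0$, the field $u$ is Lipschitz with a locally integrable constant and vanishes on $\partial\Omega$. By (4.2),
$$
\Big|\frac d{d\sigma}\log|X|\Big|\le Cm_1(|X|,\sigma)+C\|\nabla w\|_\infty. \tag{4.8}
$$
Using $m_1\le1/\sigma$ gives $|X|\ge C^{-1}|x|(\sigma/s)^C$. For small $\alpha$ it follows that $m_1\le|X|^{-\alpha}\le C|x|^{-\alpha}(s/\sigma)^{1/2}$. Inserting this in (4.8) proves (4.5).

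Thus the trajectory extends to $\sigma=0$ and stays away from the origin. Away from the origin $u\in L^2_tC^{1,1/4}$, so the first assertion follows from standard ODE theory.

**The errors are integrable.** Put $e(\sigma)=\varepsilon W(|X|,\sigma)+\|\nabla w(\sigma)\|_\infty$ and $Z=\sigma|X|^{-\alpha}$. By (4.8), $\dot Z/Z\ge(2\sigma)^{-1}-C\|\nabla w\|_\infty$. Therefore
$$W(|X|,\sigma)=\frac Z{\sigma(1+Z)^2}\le\frac{2\dot Z}{(1+Z)^2}+C\|\nabla w\|_\infty.$$
Integrating, and using (4.2), we obtain
$$
\int_0^se\,d\sigma\le C\varepsilon,\qquad\log j=\int_\sigma^sb(X(\sigma'),\sigma')\,d\sigma'+O(\varepsilon). \tag{4.9}
$$
Since $b\ge-4$, we have $J\ge C^{-1}$ everywhere. Hence $j\le CJ$.

**Proof of (4.6).** By Lemma 5, both $\xi=X$ and each $\xi=\partial_{x_i}X$ satisfy
$$
\dot\xi=(c,b)\,\xi_d+O(e|\xi|). \tag{4.10}
$$
Condition (S3) implies $|c|\le b+4$. So $n_1=|\xi'|+|\xi_d|$ and $n_\infty=\max(|\xi'|,|\xi_d|)$ obey
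$$\dot n_1\ge-(4+Ce)n_1,\qquad\dot n_\infty\le(b+4+Ce)n_\infty.$$
By (4.9), $C^{-1}|\xi(\sigma)|\le|\xi(s)|\le Cj|\xi(\sigma)|$. This proves the first two estimates in (4.6). The last follows by integrating
$$b(X,\sigma)\ge\big((C|x|)^\alpha+\sigma/A\big)^{-1}-4.$$

**Proof of (4.7).** Since $|u|\le C\alpha^2$, the trajectory stays in $B_2$. By (4.6), the trajectory and the point $re_d$ lie within $C\ell$ consecutive dyadic shells. Thus (4.1) and (2.4) give
$$
\int_0^s|\nabla v(X,\sigma)-\nabla v(re_d,\sigma)|\,d\sigma\le C\varepsilon\ell. \tag{4.11}
$$
With (4.9), this bounds $\log(J/J_r)$.

By (4.2) and (4.3),
$$\frac d{d\sigma}\log\zeta(X)=b-c\cdot\nabla h+O(e)=b+O(e).$$
Hence $\zeta(x)=\zeta(a)Je^{O(\varepsilon)}$, which completes the first estimate.

Finally, (4.10), (4.11) and (S3) give
$$|a'-x'|\le Cr\Big(\varepsilon\ell+\int_0^s|c(re_d,\sigma)|\,d\sigma\Big)\le Cr\big(\varepsilon\ell+\Psi(z)\log(1+z)\big).$$
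The lower bound for $J$ gives $\log(1+z)\le C\ell\min(z,1)$. ∎

## 5. The density

Define
$$p(x,s)=p_*(a)J^{-\gamma},\qquad\rho=p^{1/\gamma}.$$
Then $\rho$ is positive and continuous on $(\overline\Omega\setminus\{0\})\times[0,1]$. It solves the continuity equation with velocity $u$.

**Lemma 7.** For all $r$ and $s$,
$$
(\rho+p)J^{7/8}\le CW,\qquad\rho+p\le CW,\qquad N_r(\nabla\rho)+N_r(\nabla p)\le CW(r,s), \tag{5.1}
$$
$$
\|\rho-1\|_4+\|p-1\|_4+\|\partial_t\rho\|_2+\|\partial_tp\|_2\le C\alpha^2. \tag{5.2}
$$

*Proof.* By (3.2) and (4.6), $\rho+p\le C|a|^{-\alpha}J^{-1}\le C|x|^{-\alpha}J^{\alpha-1}$. Hence
$$(\rho+p)J^{7/8}\le C|x|^{-\alpha}J^{-1/16}\le CW,$$
because $A=32$. This gives both pointwise bounds.

For the gradients we need a composition estimate. Suppose $N_\tau(g)\le\omega(\tau)$ for all $\tau$, where $\omega$ varies slowly as in the first inequality of (2.4). Substitute $y=X(\sigma)$. For $x\in\Omega_r$, (4.6) gives $dx\le CJ\,dy$, $J^{-1}\le C|y|/r$ and $|y|\le Cr$. Therefore
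$$
\begin{aligned}
N_r\big(J^{-7/8}g\circ X(\sigma)\big)^4&\le Cr^{4-d}\int_{|y|\le Cr}(|y|/r)^{5/2}|g|^4\,dy\\
&\le C\sum_{\text{dyadic }\tau\le Cr}(\tau/r)^{d-3/2}\omega(\tau)^4\le C\omega(r)^4.
\end{aligned}
$$
The last step uses $d-\frac32\ge\frac12$ and $4\alpha\le\frac14$.

Now differentiate
$$\log\rho=\gamma^{-1}\log p_*(a)+\int_0^s\operatorname{div}u(X(\sigma),\sigma)\,d\sigma$$
and use $|\nabla_xX|\le C$. Apply the composition estimate to $\nabla\log p_*$, $\nabla^2v(\sigma)$ and $\nabla^2w(\sigma)$. This gives
$$N_r(J^{-7/8}\nabla\log\rho)\le C+C\int_0^s\big(\varepsilon W(r,\sigma)+\|w(\sigma)\|_{W^{2,4}}\big)d\sigma\le C.$$
Multiplying by the first bound in (5.1) proves the third.

In particular, $\|\rho\|_4+\||x|\nabla\rho\|_4\le C$. The continuity equation and Hardy's inequality then give $\|\partial_t\rho\|_2\le C\|\nabla u\|_4\le C\alpha^2$. The same argument applies to $p$.

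Let $C_1$ be a large constant. If $|x|\ge C_1r_0$, then (4.5) gives $|X(\sigma)|\ge2r_0$. So $p_*(a)=1$, and $J$ and $j$ are comparable to $1$. Consequently,
$$|\rho-1|+|p-1|\le C\int_0^s|\operatorname{div}u|(X,\sigma)\,d\sigma,$$
which has $L^4$ norm at most $C\alpha^2$ on this region. On $\{|x|\le C_1r_0\}$, the $L^4$ norm is at most $Cr_0^{1/2}$ by (5.1). ∎

For $y_d>0$ and $r=|y|\le1$, define the model pressure
$$p^\sharp(y,s)=r^{-\alpha}J_r^{-\gamma}f(y',y_d/J_r).$$

**Lemma 8.** There is a constant $C_2$ such that, for $r\le r_0/C_2$,
$$|\hat p-p^\sharp|(y,s)\le CW(r,s)\,\Theta\,(r/|y'|)^{1/2},\qquad\Theta=\varepsilon+\Psi(z)\min(z,1).$$
For $r_0/C_2\le r\le1$, we have $|\hat p-p^\sharp|\le C$.

*Proof.* The second claim follows from $\hat p+p^\sharp\le Cr^{-\alpha}$.

For the first, let $y=\hat x$ and $a^\sharp=(y',y_d/J_r)$. Choose $C_2$ so that $|a|\le r_0$. Then $p=|a|^{-\alpha}J^{-\gamma}f(a)$. By (4.6), (4.7) and $\alpha\le\varepsilon$,
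$$p^\sharp/\hat p=e^{O(\varepsilon\ell)}f(a^\sharp)/f(a).$$
For small $\varepsilon$, both $\ell$ and $e^{C\varepsilon\ell}$ are at most $CJ^{1/16}$. Hence $|e^{O(\varepsilon\ell)}-1|\le C\varepsilon J^{1/8}$.

Homogeneity gives $|f(\xi)-f(\eta)|\le C|\xi-\eta|/|\eta|$. Also,
$$|a^\sharp|\ge\max\big(|y'|,\ r/(CJ_r)\big)\ge C^{-1}(r|y'|/J_r)^{1/2}.$$
Comparing $a$ with $\hat a$, and then $\hat a$ with $a^\sharp$, we obtain from (4.7)
$$|f(a)-f(a^\sharp)|\le C|a|+C\Big|\frac{J_r\zeta(a)}{\zeta(x)}-1\Big|+C\frac{|a'-x'|}{|a^\sharp|}\le C\Theta J^{7/8}(r/|y'|)^{1/2}.$$
Since $f$ is bounded above and below, the claim follows from $pJ^{7/8}\le CW$. ∎

## 6. The fixed point

We define a map $(v,w)\mapsto(\tilde v,\tilde w)$ and show that it preserves $\mathcal S$.

### The pressure-driven part

Set $\tilde v=\alpha\mathcal L^{-1}\nabla p=\alpha\mathcal L^{-1}\nabla(p-1)$. By (2.1) and (5.2),
$$
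\|\tilde v\|_Y\le C\alpha^3. \tag{6.1}
$$
By Lemmas 3 and 7, $N_r(\nabla^2\tilde v)\le C\alpha W$. So (S2) holds for small $\alpha$.

We check (S3) for $(\tilde c,\tilde b)=-\partial_d\tilde v$. For $|x|\ge1$ we have $|\partial_d\tilde v|\le C\alpha$ and $m_A\le1$. Since $\Psi\ge e^{-\Lambda}$, (S3) holds there for small $\alpha$.

Let $r=|x|<1$. Apply (3.1) and replace $\hat p$ by $p^\sharp$. The tangential part of $\int Kp^\sharp$ vanishes by parity. Thus
$$(\tilde c,\tilde b)=(0,I)+E,\qquad I=\alpha\int_r^1\tau^{-\alpha}M(J_\tau)\frac{d\tau}\tau.$$
The function $|\omega'|^{-1/2}$ is integrable on $S_+$. So Lemma 8 and (2.5) give
$$|E|\le C\alpha m_1+C\alpha\log\frac1\alpha+\frac Cs\int_0^z\frac{\varepsilon+\Psi(\xi)\min(\xi,1)}{(1+\xi)^2}\,d\xi.$$
Since $\Psi'=\Lambda(1+\xi)^{-2}\Psi$ and $m_1=\min(z,1)/s$, it follows that
$$|E|\le C_3\big(\varepsilon+\Psi(z)/\Lambda\big)m_1.$$
The constant $C_3$ is independent of $\Lambda$, since the earlier estimates used only that $\Psi$ is increasing and at most $1$. Choose $\Lambda\ge2C_3$, and then $\varepsilon\le e^{-\Lambda}/(2C_3)$. We obtain
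$$|E|\le\Psi(z)m_1\le m_1.$$
This is the required bound on $\tilde c$.

To estimate $I$, put $\xi=s\tau^{-\alpha}$. By (4.4) and Lemma 4, $M(J_\tau)\ge2$ when $\xi\le A$. For all $\xi$,
$$0\le M(J_\tau)\le3\min\big(1,\ e^4J_0(1+\xi/A)^{-A}\big).$$
Since $\int_0^\infty e^4J_0(1+\xi/A)^{-A}d\xi\le A'$, formula (2.5) yields
$$2m_A-2\le I\le3m_{A'}.$$
Hence $m_A-4\le\tilde b\le4m_{A'}$, and (S3) is proved.

### The inertial part

Here we use forward time $t$. Put
$$\varrho=R\rho/\alpha,\qquad\Phi=-\alpha\nabla p-\varrho\,u\cdot\nabla u.$$
We have $\rho\le C|x|^{-\alpha}$ and, by Morrey's inequality, $|u|\le C\alpha^2|x|^{1/4}$. With (5.2) this gives, uniformly in time,
$$
\|\varrho\|_{12}\le C_R\alpha^{-1},\qquad\|\partial_t\varrho\|_2\le C_R\alpha,\qquad\|\varrho u\cdot\nabla u\|_4\le C_R\alpha^3. \tag{6.2}
$$
Furthermore,
$$\|\partial_t(\varrho u\cdot\nabla u)\|_{4/3}\le\|\partial_t\varrho\|_2\|u\|_\infty\|\nabla u\|_4+C\|\varrho\|_4\|u\|_{W^{1,4}}\|\partial_tu\|_{H^1}.$$
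Since $L^{4/3}\subset H^{-1}$, we get $\|\partial_t\Phi\|_{L^2_tH^{-1}}\le C_R\alpha^3$.

We claim that the linear problem
$$
\varrho\,\partial_t\tilde u-\mathcal L\tilde u=\Phi,\qquad\tilde u|_{t=0}=-\mathcal L^{-1}\Phi|_{t=0} \tag{6.3}
$$
has a unique solution in $H^1(0,1;H^1_0)$, and that
$$
\|\sqrt\varrho\,\partial_t\tilde u\|_{L^\infty_tL^2}+\|\partial_t\tilde u\|_{L^2_tH^1}\le C_R\alpha^3. \tag{6.4}
$$

To see this, take Galerkin approximations $\tilde u^N$ in eigenfunctions of $\mathcal L$, with projected initial data. The mass matrix is Lipschitz in $t$. It is positive definite because $\varrho>0$ in $\Omega$. The choice of initial data makes $U=\partial_t\tilde u^N$ vanish at $t=0$.

Differentiate the equation in time and test with $U$. Since $\mu+\lambda\ge0$,
$$\frac12\frac d{dt}\int\varrho|U|^2+\mu\|\nabla U\|_2^2\le\frac12\|\partial_t\varrho\|_2\|U\|_4^2+C\|\partial_t\Phi\|_{H^{-1}}\|\nabla U\|_2.$$
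For small $\alpha$, the first term on the right is absorbed by (6.2). Passing to the weak limit gives existence and (6.4). Uniqueness follows by testing the equation for the difference of two solutions with its time derivative.

Set $\tilde w=\tilde u-\tilde v$. Then
$$\mathcal L\tilde w=\varrho(\partial_t\tilde u+u\cdot\nabla u).$$
Hölder's inequality gives
$$\|\varrho\,\partial_t\tilde u\|_4\le\|\varrho\|_{12}\|\partial_t\tilde u\|_6,\qquad\|\varrho\,\partial_t\tilde u\|_{12/7}\le\|\sqrt\varrho\|_{12}\|\sqrt\varrho\,\partial_t\tilde u\|_2.$$
Using (2.1), (6.1), (6.2), (6.4) and the embedding $W^{2,12/7}\subset W^{1,4}$, we find
$$\|\tilde w\|_{L^2_tW^{2,4}}\le C_R\alpha^2,\qquad\|\tilde v\|_Y+\|\tilde w\|_Y\le C_R\alpha^{5/2}.$$
Thus (S1) holds for small $\alpha$, and $(\tilde v,\tilde w)\in\mathcal S$.

### Continuity

Let $(v_n,w_n)\to(v,w)$ in $\mathcal S$. By interpolation with (S1) and (S2), $u_n\to u$ in $L^1_tC^1$ on compact subsets of $\overline\Omega\setminus\{0\}$. For each $t$, we also have $u_n(t)\to u(t)$ uniformly and weakly in $W^{1,4}$.

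By (4.5), the characteristics and the Jacobians converge. So $\rho_n\to\rho$ and $p_n\to p$ pointwise. The bound $C|x|^{-\alpha}$ upgrades this to convergence in $L^{12}(\Omega)$ for each $t$, and in $L^{12}$ of space-time.

It follows that $\tilde v_n(t)\to\tilde v(t)$. It also follows that every weak limit of $\tilde u_n$ in $H^1(0,1;H_0^1)$ solves (6.3), including the initial condition. Uniqueness for (6.3) and compactness of $\mathcal S$ give $(\tilde v_n,\tilde w_n)\to(\tilde v,\tilde w)$.

Schauder's theorem now provides a fixed point. At the fixed point $\tilde u=u$, so $(\rho,u)$ solves (2.3).

## 7. Proofs of the main results

**Regularity before the singular time.** Let $q=d+\alpha$. For $s>0$ we have $W\le r^\alpha s^{-2}$. So (5.1) and Hölder's inequality give
$$\int_{\Omega_r}\big(|\nabla\rho|^q+|\nabla p|^q\big)\le Cr^{d-q+q\alpha}s^{-2q}=Cr^{(q-1)\alpha}s^{-2q}.$$
This is summable over dyadic $r$. Hence $\rho,p\in L^\infty(0,T';W^{1,q})$ for each $T'<1$. Also $\rho\le C|x|^\alpha s^{-2}$, so $\rho$ vanishes exactly at the origin.

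Work on $[0,T']$. By (2.1), $v\in L^\infty_tW^{2,q}$. Since $\rho$ is bounded there, (6.4) gives $w\in L^\infty_tH^2$. Thus $u\in L^\infty_tH^2\cap L^2_tW^{2,q}$. Interpolating with $u\in C_tH^1$ gives $u\in C_tW^{1,4}$. The transport equations, with velocity in $L^1_tW^{2,q}$, give $\rho,p\in C_tW^{1,q}$.

Since $q>d$, multiplication by $\varrho$ preserves $H_0^1$. Therefore
$$\varrho\,\partial_tu=\mathcal Lu+\Phi\in L^2_tH_0^1\cap H^1_tH^{-1}\subset C_tL^2.$$
As $\Phi\in C_tL^2$, it follows that $u\in C_tH^2$. So $(\rho,u)$ is a strong solution on $[0,1)$.

At $t=0$, (6.3) reads $\mathcal Lu_0-\alpha\nabla p_0=\varrho_0u_0\cdot\nabla u_0$. This gives (1.2).

**Blow-up.** By (5.1),
$$p\le CW\le C\min(|x|^{-\alpha},1/s).$$
For the lower bound take $x=re_d$ with $r=s^{1/\alpha}$. Then $z=1$, so $J_r\le e^4$ by (4.4), and $J\le C$ by (4.7). Since $|a|\le Cr$, estimate (3.2) gives $p(x,s)\ge1/(Cs)$. Hence
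$$C^{-1}s^{-1/\gamma}\le\|\rho\|_\infty\le Cs^{-1/\gamma}.$$
Also $p(x,s)\to p_*(x)$ as $s\to0$. This proves the stated rate, the bound on $\rho_0$, and part 3 with $\sigma_0=\alpha/\gamma$.

In the original units, (5.2) and (S1) show that $\|\rho_0-\bar\rho\|_4$, $\|u_0\|_{W^{1,4}}$ and $T$ are each at most a fixed multiple of $\alpha$. They are as small as required once $\alpha$ is small.

**Uniqueness and stability.** We return to (1.1). Let $(\rho_1,u_1)$ be another strong solution on $[0,T']$, $T'<T$. Put $\theta=\rho_1-\rho$, $\pi=P_1-P$ and $U=u_1-u$. Then
$$\partial_t\theta+\operatorname{div}(\theta u_1)+\operatorname{div}(\rho U)=0,$$
$$\partial_t\pi+u_1\cdot\nabla\pi+\gamma\pi\operatorname{div}u_1+U\cdot\nabla P+\gamma P\operatorname{div}U=0,$$
$$\rho_1(\partial_t+u_1\cdot\nabla)U-\mathcal LU=-\nabla\pi-\theta(\partial_tu+u\cdot\nabla u)-\rho_1U\cdot\nabla u.$$
Test these equations with $\theta$, $\pi$ and $U$. Write $\operatorname{div}u_1=\operatorname{div}u+\operatorname{div}U$, and use $\|U\cdot\nabla g\|_2\le C\|\nabla U\|_2\|\nabla g\|_q$ for $g=\rho,P$. For $\mathcal E=\|\theta\|_2^2+\|\pi\|_2^2+\|\sqrt{\rho_1}U\|_2^2$, this gives
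$$
\mathcal E'\le C'\big(1+\|\nabla u\|_\infty+\|\partial_tu+u\cdot\nabla u\|_3^2\big)\mathcal E. \tag{7.1}
$$
The coefficient is integrable on $[0,T']$. The constant $C'$ depends on $(\rho_1,u_1)$ only through $\sup\rho_1$. Gronwall's inequality proves uniqueness and completes the proof of Theorem 1. ∎

**Proof of Corollary 2.** Approximate $(\rho_0,u_0)$ in $W^{1,q}\times(H^2\cap H_0^1)$ by smooth data with strictly positive density. Such data satisfy (1.2) automatically, and they eventually satisfy the stated bounds.

Suppose all the corresponding solutions existed on $[0,T)$ with densities at most $N$. By (7.1), these densities would converge to $\rho(t)$ in $L^2$ for every $t<T$. Then $\rho\le N$, contradicting Theorem 1. ∎
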